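# Time-periodic solutions of the Einstein–scalar field equations near anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence of the time-periodic, asymptotically anti-de Sitter solutions of the Einstein–massless scalar field equations predicted by Maliborski and Rostworowski. They bifurcate from every spherically symmetric normal mode in odd space dimensions $d\ge3$, and from the lowest mode in even dimensions $d\ge4$. The solutions are smooth, and their frequencies form a set of one-sided density one at the linear frequency.

## 1. Introduction

Consider, in dimension $d+1$ with $d\ge3$, the equations
$$\mathrm{Ric}(g)+d\,g=(d-1)\,\mathrm d\phi\otimes \mathrm d\phi,\qquad \Box_g\phi=0\tag{1.1}$$
for a real field $\phi$. Write $s=\sin x$, $c=\cos x$, $\mu=\tan^{d-1}x$ and $\nu=sc/\mu$. In spherical symmetry,
$$g=c^{-2}\big(-AN^2\mathrm dt^2+A^{-1}\mathrm dx^2+s^2g_{S^{d-1}}\big),\qquad 0\le x<\pi/2 .$$
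With $a=AN$, the equations reduce to [BR, MR]
$$\phi_t=a\Pi,\quad \Pi_t=\mu^{-1}(\mu a\phi')',\quad N'=sc(\phi'^2+\Pi^2)N,\quad (a/\nu)'=(1/\nu)'N.\tag{1.2}$$
We impose regularity at $x=0$, the reflecting condition $\phi=O(c^d)$, and the gauge $N(t,\pi/2)=1$. Anti-de Sitter space (AdS) is $\phi=0$, $A=N=1$. Its normal modes, normalised in $L^2(\mu\,\mathrm dx)$, and their frequencies are
$$e_j=C_j\,c^dP_j^{(d/2-1,\,d/2)}(\cos2x),\qquad \lambda_j=d+2j .$$

**Previous results.** Bizoń and Rostworowski [BR] found numerically that generic small data collapse to black holes, while one-mode data appear not to. Maliborski and Rostworowski [MR] constructed time-periodic solutions numerically and perturbatively. Even the formal series requires infinitely many non-degeneracy conditions, which they checked to finite order.

Existence with reflecting boundary conditions has been proved for semilinear models on a fixed background. Chatzikaleas and Smulevici [CS1, CS2] and Berti, Langella and Silimbani [BLS] obtained frequency sets of measure zero. Silimbani [S] obtained asymptotically full measure for the conformal cubic equation on $S^3$; see also [FM]. For (1.2) itself, the latest work I know [CS3] computes the mode couplings for $d=3$ and leaves existence open. The solutions considered in [C] are driven by time-periodic boundary data, which is a different problem.

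**Theorem.** *Let $d\ge3$ and $\gamma\ge0$ be integers, with $d$ odd or $\gamma=0$. Put $\lambda=\lambda_\gamma$, and let $S_1>0$ be given by (3.2). There is a set $\mathcal E\subset(0,1)$ with*
$$\operatorname{meas}\big((0,\varepsilon)\setminus\mathcal E\big)=O(\varepsilon^{21/20})$$
*such that, for each $\varepsilon\in\mathcal E$, (1.1) has a solution of the above form with minimal period $2\pi/\Omega$, where $\Omega=\lambda(1-S_1\varepsilon)$. The functions $c^{-d}\phi$, $A$, $N$ are smooth on $\mathbb R\times[-\pi/2,\pi/2]$ and even in $x$. In every $C^n$ norm,*
$$\phi=\sqrt\varepsilon\,\lambda^{-1}e_\gamma(x)\cos\Omega t+O(\varepsilon^{3/2}),\qquad A,\,N=1+O(\varepsilon).$$

In particular, every mode of the physical model $d=3$ continues to periodic solutions, and there are arbitrarily small non-trivial smooth data that never collapse. For even $d$ and $\gamma\ge1$, the proof gives the same conclusion under the explicit condition (3.4), which I have not verified in general. No claim is made about stability or about $d=2$.

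**Method.** The plan is that of Gentile and Procesi [GP] for completely resonant equations. One takes a finite-mode solution of the infinite-dimensional bifurcation equation, splits its linearisation into finite blocks, and proves that all blocks are invertible *by arithmetic*. The small divisors are then separated and shifted by a counterterm. Their arithmetic is reduction modulo 2. Ours is reduction modulo a prime chosen for each block, together with the irrationality of $\log2$.

Since (1.2) is quasilinear, we replace their tree expansion by a Nash–Moser iteration. As in [IPT], we straighten the principal part of the linearised operator. Here this means linearising the circle map defined by bouncing light rays, which we do by Herman's Schwarzian method [He]. The weights in §5.2 are adapted from [BB].

## 2. Reformulation

Put
$$D_1=\partial_x+(d-1)\cot x,\qquad D_2=\partial_x-(d-1)\tan x,\qquad Dv=(D_1v_2,\,D_2v_1),$$
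$$J_1y=s^{1-d}\int_0^xs^{d-1}y,\qquad J_2y=-c^{1-d}\int_x^{\pi/2}c^{d-1}y .$$
Let $\mathcal H=L^2((0,\pi/2),(sc)^{d-1}\mathrm dx)$ and $\mathcal H^1=\{y\in\mathcal H:y'\in\mathcal H\}$.

**Lemma 1.**

(a) *$C_c^\infty(0,\pi/2)$ is dense in $\mathcal H^1$. Each $D_i:\mathcal H^1\to\mathcal H$ is an isomorphism with inverse $J_i$, we have $D_1^*=-D_2$, and $(sc)^{-1}J_i$ is bounded on $\mathcal H$.*

(b) *$J_i$ is bounded from $\mathcal H$ to $(sc)^{1-d/2}L^\infty$, from $(sc)^{-b}L^\infty$ to $(sc)^{1/2-b}L^\infty$ for $1/2\le b\le d/2$, from $L^\infty$ to $C^0$, and from $C^n[0,\pi/2]$ to $C^{n+1}[0,\pi/2]$.*

(c) *If a smooth $y$ is even or odd at $0$ up to $O(x^n)$, then $J_iy$ has the opposite parity up to $O(x^{n+1})$.*

*Proof.* Since $d\ge3$, (a) follows from Hardy's inequalities at both endpoints. For (b), use Cauchy–Schwarz, direct integration, and the identity $x^{-d}\int_0^xt^{d-1}y\,\mathrm dt=\int_0^1t^{d-1}y(tx)\,\mathrm dt$. Taylor's formula gives (c). ∎

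The functions $f_j=c^{1-d}e_j$ and $g_j=-C_jsP_j^{(d/2,\,d/2-1)}(\cos2x)$ form two orthonormal bases of $\mathcal H$. They satisfy
$$D_2f_j=\lambda_jg_j,\qquad D_1g_j=-\lambda_jf_j,\qquad g_j(x)=-(-1)^jf_j(\pi/2-x).\tag{2.1}$$
A classical Jacobi integral [GR, §7.391] gives
$$\|f_j/(sc)\|_{\mathcal H}^2=\|g_j/(sc)\|_{\mathcal H}^2=\lambda_j\Big(\frac2{d-2}+\frac2d\Big).\tag{2.2}$$

Consider smooth pairs $v(\tau,x)$ on $\mathbb R\times[-\pi/2,\pi/2]$ with $v(\tau+\pi,x)=-v(\tau,x)$, with $v_1$ even in $x$ and $v_2$ odd in $x$. Among these:

- $\mathcal X$ consists of the pairs with $v_1$ even in $\tau$, $v_2$ odd in $\tau$, and $v_1(\tau,\pi/2)=0$;
- $\mathcal Y$ consists of the pairs with $v_1$ odd in $\tau$ and $v_2$ even in $\tau$.

We write $|\cdot|_n$ for the $C^n$ norm and $(\cdot,\cdot)$ for the time average of the scalar product of $\mathcal H$. For $v\in\mathcal X$ define
$$N=\exp\Big(-\varepsilon\int_x^{\pi/2}sc^{2d-1}|Dv|^2\Big),\qquad a=N-\varepsilon sc^dJ_1\big(c^{d-1}|Dv|^2N\big),$$
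$$\mathcal F(\varepsilon,v)=\Omega v_\tau-aDv\in\mathcal Y .$$

Suppose $\mathcal F(\varepsilon,v)=0$. Then, with $\tau=\Omega t$,
$$\phi=\sqrt\varepsilon\,c^{d-1}v_1,\qquad \Pi=\sqrt\varepsilon\,c^{d-1}D_1v_2$$
solve (1.2). Also $A=a/N=1+O(s^2c^d)$, so the metric is smooth at the centre.

The $tx$ Einstein equation says that $\Xi=-A_t/\nu-2\mu aA\phi'\Pi$ vanishes. This holds because (1.2) gives $\Xi'=-sc(\phi'^2+\Pi^2)\Xi$, and $\Xi=0$ at $x=0$. The angular equations follow from the Bianchi identity. It therefore suffices to find zeros of $\mathcal F$.

The linearisation of $\mathcal F$ at $v$ is
$$\mathcal Lh=\Omega h_\tau-aDh-\alpha[h]\,Dv,$$
where $\alpha[h]$ is the variation of $a$. Differentiating the definition of $a$ gives
$$\alpha[h](x)=-2\varepsilon\int_0^{\pi/2}a(\min(x,y))\,\nu(\max(x,y))\,\big((sc)^{d-1}Dv\cdot Dh\big)(y)\,\mathrm dy.\tag{2.3}$$

By an *integral term* we mean a finite sum of compositions of $J_1$, $J_2$ and multiplications by smooth functions, each composition containing at least one $J_i$.

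**Lemma 2.** *The operator $\alpha/\varepsilon$ is an integral term. Both $h\mapsto\partial_x\alpha[h]/\varepsilon$ and $h\mapsto\alpha[aDh]/\varepsilon$ are sums of a multiplication operator and an integral term.*

*Proof.* Put $Dv=(Q,U)$, $b_1=sc^d$, $b_2=ac^{d-1}$ and $\partial^\pm k=k'\pm(d-1)k/(sc)$. Integration by parts gives
$$J_i(kD_iy)=ky-J_i(k'y),$$
$$J_1(kD_2y)=ky-J_1(y\,\partial^+k),\qquad J_2(kD_1y)=ky-J_2(y\,\partial^-k).$$
The coefficients $\partial^\pm k$ are smooth when $k$ vanishes at both endpoints. Thus (2.3) becomes
$$\frac{\alpha[h]}{2\varepsilon}=b_1J_1\big(\partial^+(b_2U)h_1+(b_2Q)'h_2\big)-b_2J_2\big((b_1U)'h_1+\partial^-(b_1Q)h_2\big).\tag{2.4}$$
We use (2.4) to define $\alpha$ on arbitrary pairs. The claim for $\partial_x\alpha$ follows because $b_1\cot x$ and $b_2\tan x$ are smooth. For $\alpha[aDh]$, integrate by parts again. This is allowed because $(b_2Q)'$ and $(b_1U)'$ are odd and $O(c^{d-2})$. ∎

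## 3. The bifurcation equation

The kernel of $\mathcal L_0=\lambda\partial_\tau-D$ on $\mathcal X$ is spanned by
$$w_l=\lambda_j^{-1}(f_j\cos l\tau,\ g_j\sin l\tau),\qquad l=1,3,5,\dots,\quad \lambda_j=l\lambda .$$
Its cokernel is spanned by the orthonormal family $Dw_l$.

Put $E_j=(sc)^{(d-1)/2}f_j$ and $F_j=(sc)^{(d-1)/2}g_j$, and define
$$\rho_j=\tfrac12(E_j^2+F_j^2),\qquad n_j=\int_0^x\rho_j,\qquad m^\pm_{jk}=\int_0^x(F_jF_k\mp E_jE_k).$$
By (2.1), whenever the denominator is non-zero,
$$m_{jk}^\pm=\frac{E_jF_k\pm E_kF_j}{\lambda_j\pm\lambda_k}.\tag{3.1}$$
Write $\langle y\rangle=\int_0^{\pi/2}(-\nu')y$, and note that $-\nu'=(d-1-\cos2x)/\mu\ge0$. For odd $l\ge3$ and $\lambda_j=l\lambda$, define
$$\begin{aligned}S_1&=\langle n_\gamma^2\rangle+\tfrac18\langle(m^+_{\gamma\gamma})^2\rangle,\\ S_l&=\langle n_\gamma n_j\rangle+\tfrac14\langle(m^+_{\gamma j})^2+(m^-_{\gamma j})^2\rangle,\\ S_\infty&=\tfrac2\pi\langle xn_\gamma\rangle.\end{aligned}\tag{3.2}$$
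Finally put $V^0=\int_x^{\pi/2}(-\nu')n_\gamma$ and $V_{jk}=\int_x^{\pi/2}(-\nu')m^+_{jk}$.

The next lemma is a form of the selection rule of Craps, Evnin and Vanhoof [CEV].

**Lemma 3.** *Let $n_0=(\lambda_j+\lambda_k)/2$. Then $V_{jk}$ is a linear combination of the functions $\cos2nx$ with $0\le n\le n_0+1$ and $n\ne n_0$. If $\lambda_q-\lambda_p=\lambda_j+\lambda_k$, then $\langle m^+_{jk}m^-_{pq}\rangle=0$.*

*Proof.* Let $\zeta=e^{2ix}$. The equation $\sin2x\,(e_j''+\lambda_j^2e_j)+2(d-1)e_j'=0$ gives
$$e_j\propto e^{i\lambda_jx}\Big(1+\frac{(d-1)\lambda_j}{\lambda_j-1}\zeta^{-1}+\cdots\Big).$$
Hence
$$m^+_{jk}/\mu\ \propto\ e_je_k'/\lambda_k+e_ke_j'/\lambda_j\ \propto\ \zeta^{n_0}\big(1+2(d-1)\zeta^{-1}+\cdots\big).$$
Also $d-1-\cos2x=-\frac12\zeta(1-2(d-1)\zeta^{-1}+\zeta^{-2})$. The product has no $\zeta^{n_0}$ term, which proves the first claim.

Next, $\langle m^+_{jk}m^-_{pq}\rangle=\int V_{jk}(E_pE_q+F_pF_q)$, and $q-p=n_0$. The terms with $n<n_0$ vanish by orthogonality of the Jacobi polynomials. The term with $n=n_0+1$ is odd under $x\mapsto\pi/2-x$, by (2.1). ∎

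Let $m[v,h]=\int_0^x(sc)^{d-1}Dv\cdot Dh$ and $V[v,h]=\int_x^{\pi/2}(-\nu')m[v,h]$. Then $a=1-\varepsilon V[v,v]+O(\varepsilon^2)$. For $v=w_1+O(\varepsilon)$ and $\Omega=\lambda(1-S_1\varepsilon)$, we have $\mathcal L=\mathcal L_0+\varepsilon\mathcal L_1+O(\varepsilon^2)$, where
$$\mathcal L_1h=-\lambda S_1h_\tau+V[w_1,w_1]Dh+2V[w_1,h]Dw_1 .$$
The quantity $(V[v,h]Dy,Dz)$ is the time average of $\langle m[v,h]\,m[y,z]\rangle$, and
$$m[w_l,w_{l'}]=\tfrac12m^-_{jj'}\cos(l-l')\tau+\tfrac12m^+_{jj'}\cos(l+l')\tau .$$
For $l\ne l'$, time averaging leaves only $|l-l'|=2$, and those terms vanish by Lemma 3. Therefore
$$(\mathcal L_1w_l,Dw_{l'})=\delta_{ll'}\mathcal J_l,\qquad \mathcal J_1=2S_1,\qquad \mathcal J_l=S_l-S_1\quad(l\ge3).\tag{3.3}$$

**Proposition 4.** *If $d$ is odd or $\gamma=0$, then*
$$S_l\ne S_1\quad\text{for }l=3,5,7,\dots\text{ and for }l=\infty.\tag{3.4}$$

*Proof for $d=2k+1$.* Fix a finite $l\ge3$, and choose a prime $p$ with $2\lambda_j/3<p<\lambda_j$. Nagura's theorem [N] gives a prime between $y$ and $6y/5$ for $y\ge25$. The remaining values $\lambda_j=9,15,21,25,27,33,35$ are immediate. We show that $\pi S_1$ is a $p$-integral rational number and that $\pi S_l$ is not.

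*Step 1: integrality.* Let $A_n=\partial_x-n\cot x+(n+1)\tan x$ and $H_n=-\partial_x^2+n(n-1)s^{-2}+n(n+1)c^{-2}$. Then
$$H_n=A_n^*A_n+(2n+1)^2,\qquad H_{n+1}=A_nA_n^*+(2n+1)^2,\qquad H_kE_j=\lambda_j^2E_j .$$
Moreover $A_n$ maps $s^nc^{n+1}\mathbb Z[c^2]$ into $s^{n+1}c^{n+2}\mathbb Z[c^2]$. Hence
$$E_j=\pm\frac{2}{\sqrt{\pi\Delta_j}}A_{k-1}\cdots A_0\cos\lambda_jx,\qquad \Delta_j=\prod_{n<k}\big(\lambda_j^2-(2n+1)^2\big).\tag{3.5}$$
The numbers $\lambda_j\pm(2n+1)$, $\lambda\pm(2n+1)$, $\lambda_j\pm\lambda$ and $2\lambda$ are even and lie in $(0,2p)$. They are therefore prime to $p$. By (3.1), all the $m^\pm$ terms in $\pi S_1$ and $\pi S_l$ are $p$-integral.

By (2.1), $\rho_j$ contains only even powers $\zeta^m$, with $|m|\le\lambda_j$. Thus $n_j=\frac2\pi(x+t_j)$, where $t_j$ is a $p$-integral sine polynomial. Write
$$\tfrac\pi2\nu\rho_j=\sum_{0<m<2p}b_m\sin2mx=\sum_m\beta_m\zeta^m .$$
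These coefficients are $p$-integral. The same statements hold for the index $\gamma$, with $m<p$. Now
$$\langle n_\gamma n_j\rangle=\int\nu(\rho_jn_\gamma+\rho_\gamma n_j),\qquad \int_0^{\pi/2}x\sin2mx=(-1)^{m+1}\frac{\pi}{4m}.$$
It follows that $\pi S_1$ and $\pi S_l-b_p/p$ are $p$-integral. It remains to prove $\beta_{-p}\not\equiv0\pmod p$.

*Step 2: the congruence.* Write $A_{k-1}\cdots A_0e^{i\lambda_jx}=e^{i\lambda_jx}R$, where $R$ is a polynomial of degree at most $k$ in $\tan x$ and $\cot x$. Then
$$\tfrac\pi2\rho_j=r_0+\zeta^{\lambda_j}r_++\zeta^{-\lambda_j}r_-,$$
where $r_0,r_\pm$ are $p$-integral polynomials of degree at most $2k$ in $\tan x$ and $\cot x$.

Expand everything at $\zeta=0$. The function $r_0$ is the even part in $\zeta$ of $R\bar R/\Delta_j$. At $\zeta=0$ we have $\tan x=i$ and $\cot x=-i$, so $R\bar R=\Delta_j$ there. Hence $r_0=1+O(\zeta^2)$. Also
$$\nu=\tfrac i4(-1)^k\zeta^{-1}(1+\zeta)^{2k+1}(1-\zeta)^{1-2k}.$$
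So $\nu r_0$ has constant term $i(-1)^kk$.

Let $G=\nu r_-=\sum G_m\zeta^m$. Since $\beta_0=0$, comparing coefficients gives
$$G_{\lambda_j}=-i(-1)^kk,\qquad \beta_{-p}=G_{\lambda_j-p}.$$
The function $G$ is regular at $\zeta=-1$, has a pole of order at most $4k-1<p$ at $\zeta=1$, and is $O(\zeta)$ at infinity. Thus $(1-\zeta)^pG$ is a Laurent polynomial of degree at most $p+1<\lambda_j$. As $(1-\zeta)^p\equiv1-\zeta^p$, we conclude that
$$\beta_{-p}\equiv G_{\lambda_j}=-i(-1)^kk\not\equiv0\pmod p .$$

*Step 3: $l=\infty$.* We have $\pi S_\infty=2\int\nu n_\gamma+2\int x\nu\rho_\gamma$, and the last integral is rational. The primitive of $\nu=(1-s^2)^ks^{1-2k}c$ vanishing at $\pi/2$ is $(-1)^{k-1}k\log s$ plus a rational Laurent polynomial in $s^2$. The pole of the latter is cancelled by $\rho_\gamma$. Integrate by parts and use
$$\int_0^{\pi/2}\log s=-\frac\pi2\log2,\qquad \int_0^{\pi/2}\log s\,\cos2mx=-\frac\pi{4m}.$$
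This gives $\pi S_\infty\in2(-1)^{k-1}k\log2+\mathbb Q$. So $\pi S_\infty$ is irrational, whereas $\pi S_1$ is rational.

*Proof for $d=2k$ and $\gamma=0$.* We show that $S_l>S_1$. Here $\rho_0=C(sc)^{d-1}$ for a constant $C$, and $m^+_{00}=-2C(sc)^d/d$. Put
$$B=\int\rho_0c^{2d}=\prod_{i=0}^{k-1}\frac{k+i}{3k+i}.$$
Then $V^0=\nu n_0+Cc^{2d}/(2d)$ and $\langle n_0^2\rangle=CB/d$. Using $-\nu'\le d/\mu$ and $\int\rho_0s^2c^{2d}=B/4$, we get $S_1\le9CB/(8d)$. On the other hand $S_l\ge\int V^0\rho_j$, where $\rho_j$ is replaced by $2/\pi$ if $l=\infty$.

Let $y=m^+_{jj}$ and $w=(d-1)/\sin2x$. By (2.1), $\rho_j'=-wy'$ and $y''+4\lambda_j^2y=-4w\rho_j$. Test these equations against $\sin4x$ and $\sin2x$ respectively. With $t=\cos2x$, and since $\lambda_j\ge3d$,
$$\int t^2\rho_j=\frac12\Big(1-\frac{(d-1)^2}{\lambda_j^2-1}\Big)\ge\frac49 .$$
The lower bound also holds for $l=\infty$. Note that $\rho_j$ is symmetric under $t\mapsto-t$.

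If $d=4$, then $C=12$, $B=1/7$ and $V^0=\int_{s^2}^1(1-z^2)(3-2z)\,\mathrm dz$. The even part of $V^0$ in $t$ is $(11+14t^2-t^4)/32$. Hence
$$S_l\ge\frac{11+52/9}{32}>\frac12>\frac{27}{56}\ge S_1 .$$

If $d\ge6$, Jensen's inequality in $t^2$ gives $\int c^{2d}\rho_j\ge\frac12(5/6)^d$. It therefore suffices to have $(5/6)^d>9B/2$. For $k=3$ this holds because $B=2/33$. For $k\ge4$ it follows from $B\le\frac23\,2^{-k}$ and $(25/18)^k>3$. ∎

*A check.* For $\gamma=0$, (3.2) gives $S_1=5/(4\pi)$ when $d=3$ and $S_1=13/28$ when $d=4$. The frequency shifts in central proper time, $\lambda^3(V^0(0)-S_1)$, are then $153/(4\pi)$ and $464/7$. These agree with [BR] and [MR].

**Lemma 5.** *For every $K$ there is $v^*=w_1+\varepsilon u_1+\dots+\varepsilon^Ku_K$, with $u_i\in\mathcal X$, such that $\mathcal F(\varepsilon,v^*)$ is $\varepsilon^{K+1}$ times a smooth function of $(\varepsilon,\tau,x)$.*

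*Proof.* Let $R\in\mathcal Y$ be a trigonometric polynomial in $\tau$, orthogonal to all $Dw_l$. Eigenfunction expansion solves $\mathcal L_0u=R$ with a trigonometric polynomial $u$ taking values in $\mathcal H^1\times\mathcal H^1$. Iterating $u=D^{-1}(\lambda u_\tau-R)$ and using Lemma 1 gives $u\in\mathcal X$.

The first error is $\varepsilon(V[w_1,w_1]-S_1)Dw_1$. It is orthogonal to all $Dw_l$, by (3.2) and Lemma 3, so it can be removed.

Suppose the leading error is $\varepsilon^{n+1}R$ with $n\ge1$. Add $\varepsilon^nw+\varepsilon^{n+1}u$, where $w$ is a finite combination of the $w_l$. This replaces $R$ by $R+\mathcal L_1w+\mathcal L_0u$. By (3.3) and (3.4), we can choose $w$, and then $u$, to make this zero. ∎

## 4. Light rays

Fix $\kappa=1/10$, and put $\chi=\lambda(S_\infty-S_1)$, which is non-zero by Proposition 4. In §§4–5 we assume
$$v=w_1+\varepsilon u\in\mathcal X,\qquad |u|_{r_0}\le K_0,\qquad \Omega=\lambda(1-S_1\varepsilon)+\varepsilon\xi,\qquad |\xi|\le|\chi|/2 .$$
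The auxiliary parameter $\xi$ is zero outside this section and §7.

A function is *tame* if $|f|_n\le C_n(1+|u|_{n+r_*})$ for all $n$. The loss $r_*$ depends only on $d$ and may increase finitely many times. The index $r_0$ is fixed, large compared with the final $r_*$. Constants may depend on $d$, $\gamma$, $K_0$ and the index of the norm, and $\varepsilon$ is small depending on $d$, $\gamma$, $K_0$.

We use the standard tame estimates for products, compositions, inverses and flows [Ha], and interpolation for non-integer Sobolev indices. The function $(a-1)/\varepsilon$ and all coefficients in Lemma 2 are tame.

For $|x|\le\pi/2$, let $Y_x(\tau)$ solve $\partial_xY=\Omega/a(Y,x)$ with $Y_0=\tau$. A light ray leaving the centre at time $\tau$ returns at time
$$P(\tau)=Y_{-\pi/2}^{-1}\circ Y_{\pi/2}(\tau).$$
The symmetries of $a$ give $P(\tau+\pi)=P(\tau)+\pi$ and $P^{-1}(\tau)=-P(-\tau)$. To first order,
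$$P(\tau)=\tau+\pi\Omega+\varepsilon\lambda\int_{-\pi/2}^{\pi/2}\Big(V^0(x)+\tfrac12V_{\gamma\gamma}(x)\cos(2\tau+2\lambda x)\Big)\mathrm dx+O(\varepsilon^2).$$
The oscillating term vanishes by Lemma 3. Therefore
$$P(\tau)=\tau+\pi(\lambda+\chi\varepsilon+\xi\varepsilon)+\varepsilon^2G(\tau;\varepsilon,\xi,u).\tag{4.1}$$
Here $G$ is tame, and it is Lipschitz in $(\varepsilon,\xi,u)$ with a fixed loss of derivatives.

Let $\pi\omega=\lim P^n(0)/n$. Then $\omega=\lambda+(\chi+\xi)\varepsilon+O(\varepsilon^2)$. Define
$$\mathcal D=\big\{\omega:\ |\omega l-n|\ge\tfrac12l^{-1-\kappa}\text{ for all integers }l\ge1,\ n\ne\lambda l\big\}.$$

**Lemma 6.** *Suppose $\omega\in\mathcal D$.*

(a) *There is an odd diffeomorphism $\psi$, with $(\psi-\mathrm{id})/\varepsilon$ tame and $\pi$-periodic, such that $P\circ\psi=\psi(\cdot+\pi\omega)$.*

(b) *If $\hat P,\hat\omega$ come from any other data, then at some point $|P-\hat P|$ lies between $|\omega-\hat\omega|$ and $2\pi|\omega-\hat\omega|$.*

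(c) *If also $\hat\omega\in\mathcal D$ and $\hat\varepsilon\asymp\varepsilon$, then $|\psi-\hat\psi|_n\lesssim\varepsilon^{-1}|P-\hat P|_{n+3}$ for $n\le r_0/2$.*

*Proof.* (a) Let $\Delta y=y(\cdot+\pi\omega)-y$, and let $\Pi_0$ remove the mean. On $\pi$-periodic functions of mean zero, $\Delta^{-1}$ loses $1+\kappa$ Sobolev derivatives and has norm $O(1/\varepsilon)$.

A mean-zero function $y$ determines $\psi$ through $\psi''/\psi'=y$, $\psi(0)=0$ and $\psi(\pi)=\pi$. The Schwarzian derivative of $\psi$ is $\mathsf S\psi=y'-y^2/2$. Consider
$$y=\partial^{-1}\Pi_0\Big[\tfrac12y^2+\Delta^{-1}\Pi_0\big((\mathsf SP\circ\psi)\,\psi'^2\big)\Big].$$
By (4.1), $\mathsf SP/\varepsilon^2$ is tame. So the right side is a contraction on a ball of radius $O(\varepsilon)$ in $H^1$. It also gains half a derivative:
$$\|y\|_{H^{r+1/2}}\lesssim\varepsilon\big(\|y\|_{H^r}+1+|u|_{r+r_*}\big).$$
Hence the fixed point is smooth and $y/\varepsilon$ is tame.

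By the chain rule, $\mathsf S(\psi(\cdot+\pi\omega))-\mathsf S(P\circ\psi)$ is constant. So the Schwarzian of $h=\psi(\cdot+\pi\omega)\circ(P\circ\psi)^{-1}$ has constant sign. Integrating $(h'^{-1/2})''=-\frac12(\mathsf Sh)h'^{-1/2}$ over a period shows that $h$ is a translation. If $h\ne\mathrm{id}$, then $\psi^{-1}P\psi-\mathrm{id}-\pi\omega$ has a strict sign, contradicting the definition of $\omega$. Oddness of $\psi$ follows from uniqueness of the normalised conjugacy.

(b) The function $\psi^{-1}\hat P\psi-\mathrm{id}$ takes the value $\pi\hat\omega$ somewhere, and $\psi'=1+O(\varepsilon)$.

(c) The function $z=\psi^{-1}\hat\psi-\mathrm{id}$ vanishes at $0$ and satisfies
$$z(\cdot+\pi\hat\omega)-z=(\psi^{-1}\hat P-\psi^{-1}P)\circ\hat\psi+\pi(\omega-\hat\omega).$$
Invert the difference operator. ∎

For $\omega\in\mathcal D$, define coordinates by
$$T\mp\omega X=\psi^{-1}\circ Y_{\pm x}^{-1}(\tau).$$
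The map $(\tau,x)\mapsto(T,X)$ differs from the identity by $\varepsilon$ times a tame map. It preserves the lines $x=0,\pm\pi/2$. It commutes with both reflections and with $\tau\mapsto\tau+\pi$. Since $T\mp\omega X$ are constant along light rays,
$$\Omega T_\tau=\omega aX_x,\qquad aT_x=\omega\Omega X_\tau.\tag{4.2}$$

Put $\theta=\frac{d-1}2\log(\tan x/\tan X)$. At $x=\pi/2$ we have $X_\tau=a_x=0$, so (4.2) gives $T_x=X_{xx}=0$ there. Hence $\theta_X$ vanishes at $\pi/2$. It vanishes at $0$ by parity. Thus $\theta/\varepsilon$ and $\theta_X/(\varepsilon\sin X\cos X)$ are tame.

## 5. Inverting the linearised operator

### 5.1 The equations in the new coordinates

For a function $h(\tau,x)$, write
$$\tilde h(T,X)=(\sin2x/\sin2X)^{(d-1)/2}h(\tau,x).$$
On such functions, $D_i$ acts in the variable $X$. For a pair $G$, define $E=\mathcal M\tilde G$ by
$$s^{d-1}\big(\Omega^{-1}G_2\,\mathrm d\tau-a^{-1}G_1\,\mathrm dx\big)=e^\theta\sin^{d-1}\!X\,\big(\omega^{-1}E_2\,\mathrm dT-E_1\,\mathrm dX\big).$$
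Taking the exterior derivative gives
$$\omega(\partial_T+\theta_T)E_1+(D_1+\theta_X)E_2=\mathfrak j\,\widetilde{\delta G},\qquad \delta G:=\Omega(G_1/a)_\tau+D_1G_2,\tag{5.1}$$
where $\mathfrak j=\frac\omega\Omega\det\frac{\partial(\tau,x)}{\partial(T,X)}$. Both $(\mathcal M-I)/\varepsilon$ and $(\mathfrak j-1)/\varepsilon$ are tame.

Now let $G=\Omega h_\tau-aDh$. The one-form above then equals
$$\mathrm d(s^{d-1}h_2)-\mu\star\mathrm d(c^{d-1}h_1),\qquad\text{where }\star\mathrm d\tau=(\Omega/a)\,\mathrm dx,\quad\star^2=1 .$$
By (4.2), $\star\mathrm dT=\omega\,\mathrm dX$. Hence
$$\begin{aligned}E_1&=\omega(\partial_T-\theta_T)\tilde h_1-(D_1+\theta_X)\tilde h_2,\\ E_2&=\omega(\partial_T+\theta_T)\tilde h_2-(D_2-\theta_X)\tilde h_1.\end{aligned}\tag{5.2}$$
The left side of (5.1) becomes $(\omega^2\partial_T^2-D_1D_2+W_0)\tilde h_1$, with
$$W_0=\theta_{XX}+\theta_X^2+\frac{(d-1)\theta_X}{\sin X\cos X}-\omega^2(\theta_{TT}+\theta_T^2).$$

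If $F=\mathcal Lh$, then $G=F+\alpha[h]Dv$. With $Dv=(Q,U)$,
$$\delta(\alpha[h]Dv)=\frac Qa\big(\Omega\dot\alpha[h]+\alpha[\Omega h_\tau]\big)+U\partial_x\alpha[h]+\alpha[h]\,\delta(Dv),$$
where $\dot\alpha$ is obtained by differentiating the coefficients of (2.4) in $\tau$. Substitute $\Omega h_\tau=aDh+\alpha[h]Dv+F$ and use Lemma 2. We obtain two identities:
$$\omega\tilde h_T-D\tilde h+\varepsilon\mathcal B\tilde h=\mathcal M\tilde F,\tag{5.3}$$
$$(\omega^2\partial_T^2-D_1D_2)\tilde h_1+\varepsilon\big(W_1\tilde h_1+W_2\tilde h_2+\mathcal K\tilde h\big)=\Lambda F,\tag{5.4}$$
where $\Lambda F=\mathfrak j\,\big(\delta F+(Q/a)\alpha[F]\big)^\sim$.

The functions $W_1,W_2$ are tame and $\pi$-periodic in $T$, with $W_1$ even and $W_2$ odd in $T$. The operator $\mathcal K$ is an integral term with tame coefficients, transported to $(T,X)$. The operator $\mathcal B$ is such a term plus a tame multiplication. By density, both identities hold in the sense of distributions whenever $h$ and its first derivatives lie in $L^2_\tau\mathcal H$.

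Let $\mathbb H^r=H^r_T\mathcal H$, restricted to odd time harmonics, with norm $\|\cdot\|_r$. A transported $J_i$ has the form
$$y\longmapsto\int J_i(X,X')\,k(T,X,X')\,y\big(\sigma(T,X,X'),X'\big)\,\mathrm dX',$$
where $J_i(X,X')$ is the kernel of $J_i$, and $k$ and $(\sigma-T)/\varepsilon$ are tame. At fixed $X$, its $H^r_T$ norm is therefore at most
$$C_r\int|J_i(X,X')|\,\big(\|y(\cdot,X')\|_{H^r}+|u|_{r+r_*}\|y(\cdot,X')\|_{L^2}\big)\,\mathrm dX'.\tag{5.5}$$
Let $Z=X_x^{-1}\partial_x=\partial_X+b\,\partial_T$, where $b/\varepsilon$ is tame. The kernels of the $J_i$ have constant sign, so Lemma 1(a) gives
$$\|\mathcal By\|_r+\|\mathcal Ky\|_r+\|Z\mathcal Ky\|_r\lesssim\|y\|_r+|u|_{r+r_*}\|y\|_0\qquad(r\ge0).\tag{5.6}$$

### 5.2 Small divisors

Use the basis $\varphi_{lj}=\sqrt2f_j(X)\cos lT$, with $l\ge1$ odd and $j\ge0$. Call a site $(l,j)$:

- *resonant* if $\lambda_j=\lambda l$;
- *singular* if it is not resonant and $|\lambda_j^2-\omega^2l^2|\le l^{2\kappa}$;
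- *regular* otherwise.

At a singular site $|\lambda_j-\omega l|\le\frac12l^{-4/5}$. So $l\gtrsim1/\varepsilon$, and $l$ determines $j$.

Let $M_j=(W_1f_j,f_j)$. Put $d_{lj}=\lambda_j^2-\omega^2l^2+\varepsilon M_j$ at singular sites, and $d_{lj}=\lambda_j^2-\omega^2l^2$ elsewhere. Call $(\varepsilon,v)$ *good* if
$$\omega\in\mathcal D\qquad\text{and}\qquad|d_{lj}|\ge l^{-\kappa}\ \text{ at every singular site.}\tag{5.7}$$

**Proposition 7.** *If $(\varepsilon,v)$ is good, then $\mathcal L:\mathcal X\to\mathcal Y$ is bijective, and*
$$|\mathcal L^{-1}F|_n\le C_n\varepsilon^{-1}\big(|F|_{n+r_*}+|u|_{n+r_*}|F|_{r_*}\big).$$

*Proof.* We first solve (5.4) together with the second row of (5.3).

**Step 1: weights.** Let $p_{lj}$ equal $\varepsilon^{1/2}l$, $l^{-\kappa/2}$ and $l^\kappa$ at resonant, singular and regular sites respectively. Put $q_{lj}=d_{lj}/p_{lj}$. In all three cases
$$(1+\lambda_j/l)\,|q_{lj}|^{-1}\lesssim p_{lj}^{-1}.\tag{5.8}$$
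At resonant sites this uses $\chi\ne0$. Regard $p,q$ as diagonal operators, let $\mathcal T=(\omega\partial_T)^{-1}D_2$, and substitute
$$\tilde h_1=q^{-1}y_1,\qquad \tilde h_2=\mathcal T\tilde h_1+|\partial_T|^{-1/2}y_2 .$$
Apply $p^{-1}$ to (5.4), and $|\partial_T|^{1/2}(\omega\partial_T)^{-1}$ to the second row of (5.3). The system becomes $(I+\mathcal A)y=f$.

Split $y$ into four parts: the three kinds of sites of $y_1$, and $y_2$. Each block of $\mathcal A$ is $\varepsilon$ times an operator obeying the bound in (5.6), with one weight on each side. By (5.8), the weights behave as follows.

| part | time derivatives gained | size |
|---|---|---|
| resonant | $1$ | $\varepsilon^{-1/2}$ |
| singular | $-\kappa/2$ | $1$ |
| regular | $\kappa$ | $1$ |
| $y_2$ | $1/2$ | $1$ |

So every block $\mathcal A'$ other than the singular–singular and resonant–resonant ones satisfies
$$\|\mathcal A'y\|_{r+\kappa/2}\lesssim\varepsilon^{1/2}\big(\|y\|_r+|u|_{r+r_*}\|y\|_1\big)\qquad(r\ge1).\tag{5.9}$$
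The resonant–resonant block satisfies (5.9) without the factor $\varepsilon^{1/2}$.

**Step 2: the singular block satisfies (5.9).** For $z$ supported on singular sites, consider the singular part of
$$W_1z-Mz+W_2\mathcal Tz+\mathcal K(z,\mathcal Tz),\qquad M=\operatorname{diag}(M_j).$$
Since $\frac14-\kappa\ge\kappa/2$, it suffices to show that this map gains $1/4$ derivative, with a tame bound of size $\varepsilon^{-1/2}$. This is trivial for the rows with $l\le\varepsilon^{-2}$, so let $l>\varepsilon^{-2}$.

Let $(l',j')$ be another singular site, with $m=|l-l'|\le l/2$. Then $|\omega m-n|\lesssim l^{-4/5}$ for some integer $n$. The case $n=\lambda m$ would give $\varepsilon\lesssim\varepsilon^{8/5}$, which is false. Hence $\omega\in\mathcal D$ implies
$$|l-l'|\gtrsim l^{2/3}.\tag{5.10}$$

The time average of $W_1$ is cancelled by $M$, and that of $W_2$ is zero. All other matrix elements of $W_1,W_2$ involve their harmonics $l\pm l'$, and $|l\pm l'|\gtrsim l^{2/3}$. Young's inequality gives the required gain for these terms.

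For $\mathcal K$, set
$$\Psi=e^{ilT}\,\frac{ilb\,f_j-\lambda_jg_j}{\lambda_j^2-l^2b^2}.$$
By (2.1), $Z\Psi=e^{ilT}f_j+O\big(l^{-1}(|f_j|+|g_j|)/\sin2X\big)$. Integrating by parts and using (2.2), we get, for any $y$ with $y,Zy\in\mathbb H^0$,
$$|(y,e^{ilT}f_j)|\lesssim l^{-1/2}(\|y\|_0+\|Zy\|_0).$$
By (5.10), the sum of $l^{-1/2}$ over these rows is bounded. So the projection of $y$ onto them has $\mathbb H^{1/4}$ norm $\lesssim\|y\|_0+\|Zy\|_0$. Apply this to $y=\partial_T^n\mathcal K(z,\mathcal Tz)$, use $[\partial_T,Z]=b_T\partial_T$ and (5.6), and interpolate in $n$. This gives the required gain.

**Step 3: the resonant block.** Fix resonant sites $(l,j)$ and $(l',j')$. Apply (5.4) to $h=\sqrt2\lambda_jw_l$, and pair with $\varphi_{l'j'}$.

We have $\tilde h=(\varphi_{lj},\mathcal T\varphi_{lj})+O(\varepsilon)$ and $d_{l'j'}=O(\varepsilon)$. So the left side is
$$p_{l'j'}\,q_{lj}\,(I+\mathcal A)_{l'l}+O(\varepsilon^2).$$
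On the right, $F=\varepsilon\mathcal L_1h+O(\varepsilon^2)$ and $\Lambda F=\lambda\partial_\tau F_1+D_1F_2+O(\varepsilon^2)$. By (3.3), the right side is
$$-\sqrt2\lambda_{j'}(F,Dw_{l'})+O(\varepsilon^2)=-2\varepsilon\lambda_j^2\mathcal J_l\,\delta_{ll'}+O(\varepsilon^2).$$
Since $d_{lj}=-2\lambda\chi\varepsilon l^2+O(\varepsilon^2)$, we obtain
$$(I+\mathcal A)_{l'l}\longrightarrow\delta_{ll'}\,\frac{\mathcal J_l}{S_\infty-S_1}\qquad(\varepsilon\to0),$$
uniformly in the admissible $u$.

The resonant block of $\mathcal A$ is a uniformly bounded operator placed between two factors $l^{-1}$. The convergence therefore holds in operator norm on $\mathbb H^1$, and the limit is the identity plus a compact operator. The limit is injective by Proposition 4, hence invertible.

It follows that $I+\mathcal A$ is uniformly invertible on $\mathbb H^1$ for small $\varepsilon$. Iterating $y=f-\mathcal Ay$ gives
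$$\|y\|_r\lesssim\|f\|_r+|u|_{r+r_*}\|f\|_1\qquad\text{for every }r\ge1 .$$
Thus $\|\tilde h\|_n$ obeys the bound in the proposition. This also shows that $\mathcal L$ is injective.

**Step 4: $\mathcal Lh=F$.** By (5.4), $\tilde h_1$ and $D_2\tilde h_1$ lie in $H^r_T\mathcal H^1$ for all $r$. The second row of (5.3) reads
$$\omega e^{-\theta}\partial_T(e^\theta\tilde h_2)=(D_2-\theta_X)\tilde h_1+\big(\mathcal M(F+\alpha[h]Dv)^\sim\big)_2 .$$
The right side has an $X$-derivative in $\mathbb H^0$, by (5.6) applied to $\alpha$. Since $\partial_T$ is invertible on odd harmonics, so does $\tilde h_2$. Hence the identities (5.3) and (5.4) apply to $h$, with $\mathcal Lh$ in place of $F$.

The defect $F'=\mathcal Lh-F$ therefore satisfies $(\mathcal M\tilde F')_2=0$ and $\Lambda F'=0$. By (5.1),
$$\omega e^{-\theta}\partial_T\big(e^\theta(\mathcal M\tilde F')_1\big)=-\mathfrak j\,\big((Q/a)\alpha[F']\big)^\sim .$$
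So $\|\tilde F'\|_0\lesssim\varepsilon\|\tilde F'\|_0$, and $F'=0$.

**Step 5: spatial regularity.** Now (5.3) gives
$$\tilde h=D^{-1}\big(\omega\tilde h_T+\varepsilon\mathcal B\tilde h-\mathcal M\tilde F\big),\qquad D^{-1}y=(J_2y_2,J_1y_1).\tag{5.11}$$
Use Lemma 1(b), for functions with values in $H^r_T$, together with (5.5). Each application of (5.11) costs one time derivative. After at most $d+1$ applications, all time derivatives of $\tilde h$ are continuous up to the endpoints.

Suppose $\tilde h\in C^n$. Then $\mathcal B\tilde h\in C^n$. For $i+j=n+1$ with $j\ge1$, (5.11) bounds $\partial_T^i\partial_X^j\tilde h$ by $|\varepsilon\mathcal B\tilde h-\mathcal M\tilde F|_n$ and by derivatives of $\tilde h$ of order at most $n+1$ containing fewer than $j$ derivatives in $X$. Induction on $j$ gives
$$|\tilde h|_{n+1}\lesssim\sum_{i\le n+1}|\partial_T^i\tilde h|_0+|\tilde h|_n+|u|_{n+r_*}|\tilde h|_0+|\mathcal M\tilde F|_n .$$
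Induction on $n$ gives smoothness and the stated estimate.

Finally, $h=D^{-1}\big(a^{-1}(\Omega h_\tau-\alpha[h]Dv-F)\big)$. This gives $h_1(\tau,\pi/2)=0$. With Lemma 1(c) and (2.4), it also gives the required parity at $x=0$ to every order. So $h\in\mathcal X$. ∎

## 6. The iteration

Let $I_0=[\varepsilon_0/2,\varepsilon_0]$. For a family $z(\varepsilon)$ on a subset of $I_0$, let $[z]_n$ be the sum of its supremum and its Lipschitz constant in $C^n$.

Fix an integer $m\ge r_0+2r_*+4$, and take $v^*$ from Lemma 5 with $K=14m$. Fix $K_0$ so that §§4–5 apply to $v^*+z$ whenever $[z]_{2m}\le\varepsilon_0^2$. Write $\mathcal F(z)=\mathcal F(\varepsilon,v^*+z)$. For such $z$, and for $[h]_{2m}\le1$,
$$[\mathcal F(z)]_n\lesssim1+[z]_{n+m},\qquad[\mathcal Lh]_m\lesssim[h]_{2m},\qquad[\mathcal F(z+h)-\mathcal F(z)-\mathcal Lh]_m\lesssim[h]_{2m}^2 .$$
On the set of good parameters, Proposition 7 and the identity $\mathcal L^{-1}-\hat{\mathcal L}^{-1}=\mathcal L^{-1}(\hat{\mathcal L}-\mathcal L)\hat{\mathcal L}^{-1}$ give
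$$[\mathcal L^{-1}F]_n\lesssim\varepsilon_0^{-3}\big([F]_{n+m}+[z]_{n+m}[F]_m\big).$$

The space $\mathcal X$ has smoothing operators $\mathcal S_\Theta$ satisfying, for $n\ge n'$,
$$|\mathcal S_\Theta z|_n\lesssim\Theta^{n-n'}|z|_{n'},\qquad |(1-\mathcal S_\Theta)z|_{n'}\lesssim\Theta^{n'-n}|z|_n .$$
To construct them, extend across $x=\pm\pi/2$, apply a smooth Fourier cutoff, symmetrise, and subtract the boundary value from the first component.

Put $\Theta_i=\varepsilon_0^{-(3/2)^i}$ and $z_0=0$. Let $I_{i+1}$ be the set of $\varepsilon\in I_i$ for which $(\varepsilon,v^*+z_i)$ is good. On $I_{i+1}$ define
$$z_{i+1}=z_i+h_i,\qquad h_i=-\mathcal S_{\Theta_i}\mathcal L^{-1}\mathcal F(z_i),$$
with $\mathcal L$ taken at $v^*+z_i$.

We claim that $\delta_i=[\mathcal F(z_i)]_m\le\Theta_i^{-14m}$. Lemma 5 gives this for $i=0$. Assume it up to index $i$. Since $\varepsilon_0^{-3}\le\Theta_i^{m-1}$,
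$$[h_i]_{2m}\le\Theta_i^{3m}\delta_i\le\Theta_i^{-11m}.\tag{6.1}$$
In particular $[z_{i+1}]_{2m}\le\varepsilon_0^2$.

For $n\ge2m$ we also have $[h_i]_n\le C_n\Theta_i^{3m-1}(1+[z_i]_n)$. As $\prod_{j<i}\Theta_j\le\Theta_i^2$, this gives
$$1+[z_i]_n\le C_n'\Theta_i^{6m},\qquad[h_i]_n\le C_n'\Theta_i^{9m},\tag{6.2}$$
with $C_n'$ independent of $i$ and $\varepsilon_0$. Adding the quadratic error and the smoothing error,
$$\delta_{i+1}\le C\Theta_i^{6m}\delta_i^2+C_n\Theta_i^{11m-n}\qquad(n\ge4m).$$
For $n=33m$ and small $\varepsilon_0$, this is at most $\Theta_i^{-21m}=\Theta_{i+1}^{-14m}$. The claim follows.

Interpolating between (6.1) and (6.2) gives $[h_i]_n\lesssim_n\Theta_i^{-10m}$ for every $n$. Hence, on $\bigcap I_i$, the sequence $v^*+z_i$ converges in $C^\infty$ to a zero $v=w_1+O(\varepsilon)$ of $\mathcal F$.

## 7. The measure estimate

Take $\varepsilon\in I_i$ and $\hat\varepsilon\in I_{i'}$, with the corresponding iterates and return maps $P,\hat P$. Put $\sigma=0$ if $i=i'$, and $\sigma=\Theta_{\min(i,i')}^{-1}$ otherwise. By (6.1), $|u-\hat u|_{2m}\lesssim|\varepsilon-\hat\varepsilon|+\sigma$. So (4.1) gives
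$$\big|P-\hat P-\pi\chi(\varepsilon-\hat\varepsilon)\big|_m\lesssim\varepsilon_0|\varepsilon-\hat\varepsilon|+\sigma.\tag{7.1}$$

We use the following observation twice. Let $0<\ell<1/2$, and suppose that any two parameters removed for a given reason are within $O(\ell)$ of each other whenever $\sigma\le\ell$. Then all parameters removed for that reason are covered by $O(\log(1/\ell))$ intervals of length $O(\ell)$. Indeed, one interval suffices for each step with $\Theta_i^{-1}>\ell$, and one more for all later steps.

**Failure of $\omega\in\mathcal D$.** The complement of $\mathcal D$ is the union of open intervals of length $l^{-2-\kappa}$ centred at the points $n/l\ne\lambda$. Those meeting $\{|\omega-\lambda|\le2|\chi|\varepsilon_0\}$ have $l\gtrsim1/\varepsilon_0$, with $O(\varepsilon_0l)$ values of $n$ for each $l$. Their total length is $O(\varepsilon_0^{1+\kappa})$.

Suppose $\omega$ and $\hat\omega$ lie in the same component of this complement. Let $\ell=O(\varepsilon_0^{1+\kappa})$ be its length, and let $\omega^*\in\mathcal D$ be an endpoint. By continuity of the rotation number, there is $|\xi|\le|\chi|/2$ such that the data $(\varepsilon,\xi,u)$ give a map $P^*$ with rotation number $\omega^*$.

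By Lemma 6(b), $|P^*-P|\lesssim\ell$ at some point. By (4.1), $\varepsilon|\xi|\lesssim\ell$, and so $|P^*-P|\lesssim\ell$ everywhere. Lemma 6(b) also gives $|P^*-\hat P|\lesssim\ell$ at some point. Hence $|\varepsilon-\hat\varepsilon|\lesssim\ell+\sigma$, by (7.1).

Each component is the union of the intervals it contains. Summing over the components, the removed set has measure at most a constant times
$$\sum_{l\gtrsim1/\varepsilon_0}\varepsilon_0l\cdot l^{-2-\kappa}\log l\ \lesssim\ \varepsilon_0^{1+\kappa}\log(1/\varepsilon_0).\tag{7.2}$$

**Failure at a singular site.** Again $l\gtrsim1/\varepsilon_0$, with $O(\varepsilon_0l)$ possible values of $j$. Suppose that $\omega,\hat\omega\in\mathcal D$, that both parameters violate (5.7) at $(l,j)$, and that $\sigma\le l^{-2-\kappa}$. Then
$$l^2|\omega-\hat\omega|\lesssim l^{-\kappa}+|\varepsilon M_j-\hat\varepsilon\hat M_j|.\tag{7.3}$$
The right side is bounded. So Lemma 6(b) and (7.1) give $|\varepsilon-\hat\varepsilon|+|P-\hat P|_m\lesssim l^{-2}$. By Lemma 6(c), the two conjugacies differ by $O(l^{-1})$.

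The function $\varepsilon W_1$ depends in a Lipschitz way on $\varepsilon$, $\omega$, $v$ and $\psi$, in a norm of fixed order. Hence $|\varepsilon M_j-\hat\varepsilon\hat M_j|\lesssim l^{-1}$, uniformly in $j$. Returning to (7.3), we get $|\omega-\hat\omega|\lesssim l^{-2-\kappa}$, and therefore $|\varepsilon-\hat\varepsilon|\lesssim l^{-2-\kappa}$. The set removed for this reason is again bounded by (7.2).

Thus a solution exists for all $\varepsilon\in I_0$ outside a set of measure $O(\varepsilon_0^{21/20})$. Taking the union over small dyadic $\varepsilon_0$, and passing from $v$ to $(g,\phi)$ as in §2, proves the Theorem. ∎
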